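\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newcommand{\cx}{{\mathbb C}}
\newcommand{\oR}{{\mathbb R}}
\newcommand{\oZ}{{\mathbb Z}}
\newcommand{\oP}{{\mathbb P}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\reg}{{\rm reg}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
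\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A Nahm construction of Coulomb branches]{Line bundles on cameral curves and a Nahm construction of Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The correspondence between monopoles, Nahm's equations and spectral curves is extended to the Coulomb branch of an arbitrary reductive group and representation, at any finite gauge coupling. The Coulomb branch is shown to be a closed hyperk\"ahler subvariety of the moduli space of Nahm's equations on an explicit finite graph. Its twistor lines are shown to be exactly the spectral data which satisfy an analogue of Hitchin's vanishing and positivity conditions. The examples include the spaces of rational maps into flag manifolds of type $E$ and the Moore--Tachikawa varieties.
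\end{abstract}

\maketitle

\section{Introduction}

The moduli space of $SU(2)$-monopoles of charge $k$ has three classical descriptions. It is a space of rational maps \cite{Don}, and it is a space of solutions to Nahm's equations. Up to a phase, it is also the space of curves $S\subset T\oP^1$ which satisfy a reality condition, on which a line bundle $L^2$ is trivial, and for which $H^0(S,L^s(k-2))=0$ when $0<s<2$ \cite{Hit}. The first description gives the complex structure, and the second shows that the metric is positive and complete. The third says which real sections of the twistor space are twistor lines. Its vanishing condition cannot be omitted \cite{HMR}.

Bielawski \cite{Bie} used the generalised Legendre transform to produce many further metrics out of spectral curves and sections of line bundles. That construction is local and involves a cycle on the curve. Different cycles can give different metrics with the same twistor space, and the construction does not say which of them, if any, is positive and complete.

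The principal examples of this kind of geometry are the Coulomb branches $X(G,N)$ of three-dimensional gauge theories, where $G$ is a connected reductive group and $N$ a representation. They were defined as affine varieties by Braverman, Finkelberg and Nakajima \cite{BFN}, which generalises the first description above. Their twistor spaces were described in \cite{BDG,BF}. Descriptions by Nahm's equations exist in special cases, notably for $N=0$ \cite{Bie97}, for monopoles with classical structure group \cite{HuMu}, and for quivers of affine type $A$ \cite{Ch,NT}. Bielawski and Foscolo \cite{BF} reduce the general problem to the existence of a complete metric on an auxiliary hyperspherical variety. They suggest that this variety might be a hyperk\"ahler submanifold of a hyperk\"ahler quotient, and they verify this in several cases. The recent work of Odaka \cite{Od} on symplectic singularities concerns conical metrics and proceeds through K\"ahler--Einstein theory.

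We extend the second and the third description to every $X(G,N)$ and every finite coupling. The roots and weights cut the Cartan subalgebra into chambers, and we consider Nahm's equations of rank $|W|$, where $W$ is the Weyl group, on the graph dual to these chambers. Theorem \ref{one} states that $X(G,N)$ is a closed hyperk\"ahler subvariety of the resulting moduli space. Its metric is therefore an $L^2$-metric, and it is complete when $X(G,N)$ is smooth, as expected in \cite{BF}. Theorem \ref{two} is the analogue of Hitchin's theorem. It says that a real section is a twistor line if and only if finitely many Hermitian forms are positive and finitely many segments of line bundles on its cameral curve have no cohomology.

The embedding into the Nahm moduli space is algebraic (\S\ref{graph}). It rests on the observation that a Nahm pole made of two-dimensional representations is the same thing as a Demazure operator. The main point is that the image is a complex subvariety for \emph{all} complex structures. This is a real-analytic condition, so it is enough to verify it for well-separated configurations, which we do in \S\ref{main}. The algebra we use is a version of Webster's extended category \cite{Web}, combined with Teleman's description of Coulomb branches \cite{Tel}. Nahm's equations on graphs have been studied by Maiza \cite{Mai}. The conical limit of infinite coupling is not considered here.

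\section{Nahm's equations and positive forms}\label{nahm}

For a matrix-valued holomorphic function we write $f^\star(\zeta)=f(-1/\bar\zeta)^*$. A polynomial $f$ of degree at most $2m$ is \emph{real} if $f^\star=(-\zeta^{-2})^mf$.

A \emph{form} on a holomorphic vector bundle $E$ over $\cx$ is a pairing of the fibres at $\zeta$ and $-1/\bar\zeta$, given in a frame by $H(f,f')=f'^\star Hf$, where $H=H^\star$ is holomorphic and invertible on $\cx^*$. Using $H$ as a transition function, we obtain a bundle $E_H$ of degree $0$ on $\oP^1$, with a Hermitian form on its global sections.

We call $H$ \emph{positive} if $H^0(E_H(-1))=0$ and this Hermitian form is positive definite. Equivalently, $H=g^\star g$ with $g$ holomorphic and invertible on $\cx$. Positivity is an open condition. The factor $g$ is unique up to a constant unitary matrix, and locally it can be chosen to depend real-analytically on $H$.

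Nahm's equations are
$$\dot A=[A,A_+],\qquad A=A_0+A_1\zeta+A_2\zeta^2,\qquad A_+=T_0+\tfrac12A_1+A_2\zeta,$$
where $A(s)$ is a real $d\times d$ matricial polynomial and $T_0(s)$ is skew-Hermitian. If $\dot g=-A_+g$, then $\hat A=g^{-1}Ag$ is independent of $s$. Since $A_++A_+^\star=A/\zeta$, we also have
\begin{equation}\label{flow}\tfrac{d}{ds}(g^\star g)=-g^\star g\,\hat A/\zeta.\end{equation}

We need three complete hyperk\"ahler manifolds; see \cite{Kr,Bie97}, and \cite[Appendix]{Bie17} for completeness. In each case, evaluation of the indicated matrices at any $\zeta\in\cx$ identifies the complex structure $I_\zeta$ with that of an affine variety.

\begin{itemize}
\item[(M)] The flat space of pairs $(B,\tilde B)$ of $d\times d$ matrices. Its twistor lines $(B+\zeta\tilde B^*,\tilde B-\zeta B^*)$ are the entire pairs with $\tilde B^\star=B/\zeta$. The moment maps for $U(d)\times U(d)$ are $\tilde BB$ and $-B\tilde B$.
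\item[(I)] Solutions on $[0,\ell]$, modulo gauge transformations trivial at the ends. Taking $g(0)=1$, the pair $(\hat A,g(\ell))$ identifies this space with $T^*GL_d$. The moment maps are $A(0)$ and $-A(\ell)$.
\item[(P)] For $d=2k$, solutions on $(0,\ell]$ with a pole at $0$ whose residue is $k$ copies of the two-dimensional representation of $\mathfrak{su}(2)$, again modulo gauge transformations trivial at the ends. In $k\times k$ blocks, $g$ is normalised by
$$g=(1+o(1))g_0,\qquad g_0=\begin{pmatrix}s^{1/2}&-\zeta s^{-1/2}\\0&s^{-1/2}\end{pmatrix},\qquad \hat A=\begin{pmatrix}a&Y\\1&a\end{pmatrix}.$$
The pair $(\hat A,g(\ell))$ identifies this space with the product of a Slodowy slice and $GL_d$. The moment map for $U(d)$ is $-A(\ell)$. The moment map for the centraliser $U(k)$ of the pole is $2a$; in particular, $a$ is a real quadratic polynomial.
\end{itemize}
We scale the metrics so that the complex symplectic forms are $\tr d\tilde B\wedge dB$ and $d\tr(\hat Ag^{-1}dg)$. Put
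$$H^s=e^{-s\hat A/\zeta}\ \text{ in case (I)},\qquad H^s=Je^{-s\hat A/\zeta},\quad J=\begin{pmatrix}0&-\zeta\\ \zeta^{-1}&0\end{pmatrix}\ \text{ in case (P)}.$$
The next lemma is a version of the argument in \cite{Hit}.

\begin{lemma}\label{lines}
An entire curve $(\hat A(\zeta),g(\zeta))$ is a twistor line of {\rm(I)} or {\rm(P)} if and only if the following hold: $\hat A$ is a real quadratic (respectively, $a$ is a real quadratic and $Y$ a real quartic), $g^\star g=H^\ell$, and $H^s$ is positive for $0<s\le\ell$.
\end{lemma}

\begin{proof}
In case (I), necessity follows from \eqref{flow}. In case (P), \eqref{flow} gives $g(s)^\star g(s)=H^0e^{-s\hat A/\zeta}$ for some $H^0$. The asymptotics of $g$ show that $H^0$ agrees with $J$, except possibly in the lower right block. The identity $(H^0\hat A/\zeta)^\star=H^0\hat A/\zeta$ and the reality of $a$ force that block to vanish and $Y$ to be real.

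Conversely, write $H^s=g(s)^\star g(s)$. Then $A=g\hat Ag^{-1}$ is entire and satisfies $A^\star=-A/\zeta^2$, so it is a real quadratic. Moreover, $A_+=-\dot gg^{-1}$ is entire and $A_++A_+^\star=A/\zeta$. Hence $A_+$ has the required shape and Nahm's equations hold.

It remains to check the pole in case (P). With $\Delta_s=\diag(s^{1/2},s^{-1/2})$ we have
\begin{equation}\label{scale}H^s_{a,Y}=\Delta_s\,H^1_{sa,s^2Y}\,\Delta_s,\qquad H^1_{0,0}=g_0(1)^\star g_0(1).\end{equation}
For small $s$ we can therefore take $g(s)=\tilde g(s)\Delta_s$, with $\tilde g$ analytic and $\tilde g(0)=g_0(1)$. This gives the required pole and normalisation.
\end{proof}

\begin{lemma}\label{proper}
For every complex structure, each of the manifolds {\rm(M), (I), (P)} has an invariant K\"ahler potential which is proper and bounded below.
\end{lemma}

\begin{proof}
Case (M) is clear. In the other cases $SU(2)$ rotates the complex structures, so we need only consider $\zeta=0$. Take $T_0=0$ and write $A_0=T_2+iT_3$, $A_1=2iT_1$ with skew-Hermitian $T_j$. Put $u=\sum|T_j|^2$. The sum of the moment maps of two rotations is the potential (\cite[\S3E]{HKLR}, \cite{Bie97})
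$$\Psi=\int_0^\ell\bigl(u+|T_1|^2\bigr)ds,$$
up to a positive factor. In case (P) we take the finite part of the integral. Since $|\dot u|\le Cu^{3/2}$, a bound on the integral of $u$ over an interval bounds $u$ on that interval. This settles (I).

In case (P), let $e=|A_0|^2-\sum|\lambda_i|^2\geq0$, where the $\lambda_i$ are the eigenvalues of $A_0$. The $\lambda_i$ and the differences $|T_i|^2-|T_j|^2$ are constant, so $u=\frac32e+u_0$ with $u_0$ constant. Nahm's equations give $\ddot u=6\sum|\dot T_j|^2$. Hence, by Henrici's inequality for the departure from normality,
$$\ddot e\ge|[A_0,A_0^*]|^2\ge ce^2.$$
Comparison with $C(s-s_1)^{-2}+C(s_2-s)^{-2}$ bounds $e$ on compact subsets of $(0,\ell)$, uniformly over all solutions. By convexity it also bounds $\dot e$ there. In particular $u_0\ge-C$.

Let $L=\ell/8$ and $\mathcal I=\int_0^L\sum|\frac{d}{ds}(sT_j)|^2ds$. The integrand equals $u+s\dot u+s^2\ddot u/6$, so the finite part of $\int_0^Lu$ is
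$$3\mathcal I-2Lu(L)-\tfrac12L^2\dot u(L).$$
The constant $|T_1|^2-u/3$ is at least $-u(L)/3$. Combining these facts,
$$\Psi\ge4\mathcal I+\tfrac12\ell u_0+2\int_L^\ell e\,ds-C.$$

Finally, put $r=|a|+|Y|^{1/2}$. By \eqref{scale}, the solutions with $r=1$ form a compact family on some interval $(0,\delta]$, and none of them is proportional to $1/s$. Rescaling gives $\mathcal I\ge cr$ for large $r$. Thus a bound on $\Psi$ bounds $(a,Y)$, which controls the solution near the pole, and it bounds $u$ on each interval $[\delta',\ell]$. The sublevel sets of $\Psi$ are therefore compact.
\end{proof}

The moment maps defined by these potentials are the ones listed above. Indeed, the difference is a central constant, and both vanish on the centre at the solution with $\hat A=0$, respectively $a=Y=0$.

\section{Coulomb branches and line bundles on cameral curves}\label{coulomb}

Let $\ft$ be a Cartan subalgebra of $G$, let $\Lambda\subset\ft_\oR$ be the cocharacter lattice, and let $\Phi$ be the set of roots. Put $d=|W|$ and $\hat W=\Lambda\rtimes W$. Until \S\ref{other} we assume that the derived group of $G$ is simply connected. Let $\beta_1,\dots,\beta_r$ be the nonzero weights of $N$, listed with multiplicity.

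Let $\sK$ be the field of rational functions of $(y,\nu,\mu)\in\ft\times\Spec\cx[\Lambda]\times\cx$. We write $P=\cx[\ft][\mu]$ and $m_j=\beta_j(y)+\mu$. The group $\hat W$ acts on $\sK$, with $\lambda\in\Lambda$ acting as multiplication by $\nu^\lambda$. An affine root $\theta$ with linear part $\alpha$ defines a Demazure operator
$$\partial=\frac1{2\alpha}(1-s_\theta),\qquad \partial^2=0,\qquad\alpha\partial+\partial\alpha=1.$$
Together with $P$ and $\hat W$, these operators generate the affine nil-Hecke algebra $\sH$. We recall the following facts.

\begin{itemize}
\item \cite{KK} The algebra $\sH$ has a $P$-basis consisting of elements $\delta_w^{-1}w+(\text{lower terms})$, $w\in\hat W$, where ``lower'' refers to the Bruhat order. Here $\delta_w$ is the product of the linear parts of the affine root hyperplanes separating the fundamental alcove from its image under $w$.
\item \cite{BFM} The algebra $\sH$, which contains $\End_{P^W}P$, is isomorphic to $\Mat_d(Z)$, where $Z=\cx[X(G,0)][\mu]\subset\sK^W$.
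\item \cite[Theorem 1]{Tel} Let $\varepsilon(\nu^\lambda)=\nu^\lambda\prod m_j^{\beta_j(\lambda)}$ and $R=\{f\in Z;\ \varepsilon(f)\in Z\}$. Then $X=X(G,N)$ is the fibre over $\mu=0$ of the affine variety $\sX=\Spec R$.
\item \cite[\S\S5,6]{BFN} The variety $X$ is normal and irreducible, and its Poisson structure, which is generically dual to $\langle dy\wedge d\log\nu\rangle$, is symplectic on $X_\reg$. The open set $\sX^\circ\subset\sX$ where all $\alpha(y)$ and $m_j$ are nonzero is the quotient by $W$ of the corresponding set of triples $(y,\nu,\mu)$.
\end{itemize}

\subsection{Chambers}
A \emph{coupling} is a $W$-invariant inner product on $\ft_\oR$. Any coupling can be written as
\begin{equation}\label{coupling}(x,x)=\sum_{\alpha\in\Phi}\ell_\alpha\alpha(x)^2+\sum_\chi\ell_\chi\chi(x)^2,\end{equation}
where $\chi$ runs over finitely many nontrivial characters of $G$, all the $\ell$'s are positive, and $\ell_\alpha$ is $W$-invariant. We consider three kinds of walls in $\ft_\oR$:
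$$\alpha\in\oZ\ \ (\text{root walls}),\qquad\beta_j\in\varphi_j+\oZ\ \ (\text{matter walls}),\qquad\chi\in\varphi_\chi+\oZ\ \ (\text{coupling walls}).$$
To choose the shifts, we split the list of weights into $W$-orbits and take one generic $\varphi\in(0,1)$ for each orbit and for each $\chi$. The walls are then distinct, the arrangement is $\hat W$-invariant, and its chambers are bounded.

The group $\hat W$ acts freely on chambers, because its torsion elements lie in the affine Weyl group of the coroot lattice. Consequently the stabiliser of a root facet is $\{1,s_\theta\}$, and other facets have trivial stabilisers. Let $C_0$ be the dominant chamber adjacent to the origin.

Regard chambers as the objects of a category. The morphisms $\sA(C,C')$ are operators on $\sK$, generated by the following:
\begin{itemize}
\item the elements of $P$, from $C$ to $C$, and $w\in\hat W$, from $C$ to $wC$;
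\item for a matter facet with $C_-$ on its negative side and $C_+$ on its positive side, $B=m_j:C_-\to C_+$ and $\tilde B=1:C_+\to C_-$;
\item for a coupling facet, the operator $1$ in both directions;
\item for a root facet $\theta=0$ of $C$, with $\theta>0$ on $C$, the operator $\partial:C\to C$.
\end{itemize}
The operator $1=s_\theta(1-2\alpha\partial)$ then crosses root facets as well. We write $\sA$ for the sum of the $\sA(C,C')$ over a set of representatives of the finitely many $\hat W$-orbits of chambers, chosen in the fundamental alcove. Put $\sV_C=\sA(C_0,C)\cdot1\subset\sK$. Traces are taken over $\sK^W$.

\begin{proposition}[cf.\ \cite{Web}]\label{algebra}\
\begin{itemize}
\item[(i)] The traces of the elements of $\sA(C,C)$ are exactly the elements of $R$.
\item[(ii)] Let $\sX^s\subset\sX$ be the open set where the trace form of $\sA$ has maximal rank. Over $\sX^s$, the $\sV_C$ are vector bundles of rank $d$ and $\sA=\End(\bigoplus\sV_C)$. The set $\sX^s$ contains $\sX^\circ$ and $X_\reg$.
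\end{itemize}
\end{proposition}

\begin{proof}
For $x\in C$ put $n_j(C)=\lceil\beta_j(x)-\varphi_j\rceil$, and let $\Gamma_C=\prod m_j^{n_j(C)}$. For an operator $\ba=\sum a_ww$, viewed as going from $C$ to $C'$, set
$$\ba^\sharp=\Gamma_{C'}^{-1}\varepsilon(\ba)\Gamma_C=\sum a_w\,(\Gamma_{wC}/\Gamma_{C'})\,w.$$
We claim that
\begin{equation}\label{sharp}\sA(C,C')=\{\ba\in\sH;\ \ba^\sharp\in\sH\}.\end{equation}
The inclusion $\subset$ holds because $\sharp$ respects composition, exchanges the values $m_j$ and $1$ of $B$ and $\tilde B$, and fixes the other generators.

For the converse, we may assume that $C$ and $C'$ lie in the fundamental alcove. Let $\pi_w$ be the numerator of $\Gamma_{C'}/\Gamma_{wC}$ in lowest terms. If $\ba$ belongs to the right-hand side of \eqref{sharp} and $w$ is maximal in its support, then $a_w\in(\pi_w/\delta_w)P$. Now follow $w$ by the crossings along a generic segment from $wC$ to $C'$, inserting $\partial$ at each root wall. Since distinct $m_j$ are coprime, the result is a nonzero constant multiple of $(\pi_w/\delta_w)w$, plus lower terms. By induction these elements form a $P$-basis of both sides of \eqref{sharp}.

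We have $\tr\ba^\sharp=\varepsilon(\tr\ba)$, and $f^\sharp=\varepsilon(f)$ for $f\in Z$. Hence (i) follows from \eqref{sharp}.

The complement of $\sX^s$ is defined by the ideal $\mathfrak d$ generated by the determinants $\det(\tr\ba_i\bb_j)$ of maximal size. Over $\sX^s$ the order $\sA$ is locally free with nondegenerate trace form, so it is an Azumaya algebra. The symmetriser of $W$ is an idempotent of rank one in $\sA(C_0,C_0)$, and it splits $\sA$ as stated. At a point of $\sX^\circ$, the functions on the $W$-orbit of $(y,\nu,\mu)$ form a simple module, so $\sX^\circ\subset\sX^s$.

For $X_\reg$ we argue as in \cite{BG}. Let $\lambda$ also translate $y$ by $\hbar\lambda$, and replace $\alpha$ and $m_j$ in the generators by the equations $\alpha-n\hbar$ and $m_j-(\varphi_j+n)\hbar$ of the walls. The construction of the basis is unchanged, so we obtain a flat deformation of $\sA$. Commutators in this deformation extend each $\{f,\cdot\}$, $f\in R$, to a derivation of $\sA$. Derivations commute with the trace, so $\mathfrak d$ is a Poisson ideal. Its zero set in $X$ is a proper Poisson subvariety, and therefore it misses $X_\reg$.
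\end{proof}

For a root facet $F$ of $C$ we put $\sV_F=\ker\partial\subset\sV_C$, so that $\sV_C=\sV_F\oplus\alpha\sV_F$.

\subsection{The real structure}
A \emph{cell} $c$ is a chamber or a root facet. For $x\in c$, define $z_c\in\ft_\oR$ by
$$(z_c,\cdot)=\sum_{\alpha\in\Phi}\ell_\alpha\lceil\alpha(x)\rceil\alpha+\sum_\chi\ell_\chi\lceil\chi(x)-\varphi_\chi\rceil\chi.$$
By \eqref{coupling}, $z_{wc}=wz_c$ for all $w\in\hat W$. Moreover, for an affine root $\theta$,
\begin{equation}\label{alcove}\theta>0\text{ on }c\quad\Longrightarrow\quad\theta(z_c)>0.\end{equation}
Indeed, $\theta(z_c)(\alpha^\vee,\alpha^\vee)=(z_c-z_{s_\theta c},\alpha^\vee)$ is a sum of nonnegative terms, and the term indexed by $\alpha$ is positive.

For $z\in\ft_\oR$ put
$$h_{c,z}=e^{-(z,y)/\zeta}\prod_{\alpha\in\Phi}\bigl(\alpha(y)/\zeta\bigr)^{\lfloor\alpha(x)\rfloor}\prod_j(m_j/\zeta)^{-n_j(c)},\qquad h_c=h_{c,z_c}.$$
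We define an antilinear involution $\star$ on meromorphic functions of $(\zeta,y,\nu,\mu)$ by $\zeta^\star=-1/\zeta$, $y^\star=-y/\zeta^2$, $\mu^\star=-\mu/\zeta^2$ and
\begin{equation}\label{real}\nu^\lambda(\nu^\lambda)^\star=\frac{h_c}{h_{c+\lambda}}=(-1)^{\sum_{\alpha>0}\alpha(\lambda)}\,e^{(\lambda,y)/\zeta}\prod_j(m_j/\zeta)^{\beta_j(\lambda)}.\end{equation}
Finally, we define pairings on $\sV_c$ by
\begin{equation}\label{forms}H_{c,z}(f,f')=\sum_{w\in W}w\bigl(h_{c,z}ff'^\star\bigr),\qquad H_c=H_{c,z_c}.\end{equation}

An element $w\in\hat W$ carries $H_c$ to $H_{wc}$, and the adjoint of $y$ is $-y/\zeta^2$. At the three kinds of facets we have
\begin{equation}\label{adj}
\begin{aligned}
H_{C_-}(f,\tilde Bf')&=H_{C_+}(Bf,f')/\zeta&&\text{(matter)},\\
H_{C_+}(f,f')&=H_{C_-}(e^{-\ell_\chi\chi/\zeta}f,f')&&\text{(coupling)},\\
H_C(f,f')&=H_{C,z_F}(e^{-\ell_\alpha\alpha/\zeta}f,f'),\quad H_{C,z_F}=J\otimes H_F&&\text{(root)}.
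\end{aligned}
\end{equation}
The last identity refers to the decomposition $\sV_F\oplus\alpha\sV_F$. It holds because $h_{C,z_F}=-\zeta h_F/\alpha$ and $s_\theta$ preserves $H_F$. It implies that the adjoint of $\partial$ with respect to $H_{C,z_F}$ is $-\zeta^2\partial$.

Thus $\sA$, with scalars extended to holomorphic functions on $\cx^*\times\ft/W$, is closed under adjoints. Taking traces, we see that $\star$ defines an antiholomorphic involution $\tau$ of $\cx^*\times\sX$, which preserves $\cx^*\times\sX^s$. The \emph{twistor space} of $X$ is $\cx\times X$ glued to its complex conjugate by $\tau$ (cf.\ \cite{BDG,BF}).

The pairings \eqref{forms} are holomorphic. Indeed, adjunction reduces the claim to $H_{C_0}(f,1)$, which is an antisymmetrisation divided by $\prod_{\alpha>0}\alpha$. This expression does not vanish identically on any fibre, and the kernel of the pairing is a submodule. Hence the pairings are nondegenerate over $\sX^s$.

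\begin{definition}\label{adm}
A \emph{spectral datum} is a holomorphic map $\sigma:\cx\to X_\reg$ whose graph over $\cx^*$ is $\tau$-invariant. Let $E_c$ and $E_{C,z}$ be the bundles on $\oP^1$ defined by the forms $H_c$ on $\sigma^*\sV_c$ and $H_{C,z}$ on $\sigma^*\sV_C$. We call $\sigma$ \emph{admissible} if:
\begin{itemize}
\item[(a)] $H_c$ is positive for every cell $c$;
\item[(b)] $H^0(E_{C,z}(-1))=0$ for $z$ in the open segment from $z_C$ to $z_F$, where $F$ is any root facet of $C$, and for $z$ in the segment from $z_C$ to $z_{C'}$, where $C'$ is any chamber sharing a coupling facet with $C$.
\end{itemize}
\end{definition}

Modulo $\hat W$ there are only finitely many cells and segments. By continuity, the forms occurring in (b) are positive when $\sigma$ is admissible.

\begin{remark}
The image of $\sigma$ in $\ft/W$ defines a real cameral curve $S\subset\ft\otimes\sO(2)$. The bundle $E_{C,z}$ is the direct image of a sheaf $L_{C,z}$ on $S$, which is a line bundle when $S$ is smooth. Changing $z$ by $z'$ tensors it with the line bundle with transition function $e^{-(z',y)/\zeta}$. For smooth $S$, condition (b) therefore says that certain straight segments in the Jacobian avoid the theta divisor.
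\end{remark}

\section{Nahm's equations on a graph}\label{graph}

Consider the graph with one vertex for each $\hat W$-orbit of chambers and one edge for each orbit of facets. A root facet gives an edge with one free end. To a matter facet we attach the manifold (M). To a coupling facet we attach (I), with length $\ell_\chi$. To a root facet we attach (P), with length $\ell_\alpha$ and with the pole at the free end.

Let $f_F\in\{\beta_j,\chi,\alpha\}$ be the linear form defining the facet $F$. We multiply the metric attached to $F$ by $\varrho_F=\vol(F)/|f_F|$, and we let $\sN$ be the product of these manifolds. The group $K$, which has a factor $U(d)$ for each vertex and a factor $U(d/2)$ for each pole, acts on $\sN$. Its moment map equations are
\begin{equation}\label{kirch}a=0\ \text{ at each pole},\qquad\sum_{F\subset\bar C}\pm\varrho_FA_{C,F}=0\ \text{ at each vertex }C.\end{equation}
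Here $A_{C,F}$ is the relevant one of $\tilde BB$, $B\tilde B$, $A(0)$, $A(\ell)$, and the sign is $+$ when $f_F$ points out of $C$.

Let $\sB$ be the hyperk\"ahler quotient of $\sN$ by $K$. It is a complete metric space. Its points with stabiliser equal to the scalars form a hyperk\"ahler manifold $\sB^s$.

By Lemma \ref{proper}, the Kempf--Ness theorem for a proper potential applies \cite{HL,May}. Every closed $K^\cx$-orbit contains exactly one $K$-orbit of zeros of the real moment map. Moreover, evaluation at any $\zeta\in\cx$ is a homeomorphism $\ev_\zeta$ from $\sB$ onto one and the same affine complex-symplectic quotient. We identify $\sB$ with this affine variety by $\ev_0$ and put $R_\zeta=\ev_\zeta\circ\ev_0^{-1}$. The twistor line through $p$ is then $\zeta\mapsto R_\zeta(p)$.

The quotient of $\{a=0\}\subset{\rm(P)}$ by $GL_{d/2}$ is the variety of pairs $(A,\partial)$ with $\partial^2=0$ and $A\partial+\partial A=1$. The identification is
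$$A=g\hat Ag^{-1},\qquad\partial=g\begin{pmatrix}0&1\\0&0\end{pmatrix}g^{-1}.$$
Let $\sQ$ be the affine quotient by $K^\cx$ of the locus $\{a=0\}\subset\sN$. It parametrises semisimple representations of a quiver with relations, so its ring of functions is generated by traces of closed paths. The points of $\sB^s$ are the simple representations in $\sB$.

The spaces $\sV_C$ form such a representation, as follows:
\begin{itemize}
\item on a matter edge take $B$ and $\tilde B$;
\item on a coupling edge take $\hat A=\chi(y)$ and $g=1$;
\item on a root edge take $a=0$, $Y=\alpha(y)^2$ on $\sV_F$, and $g(f,f')=f+\alpha f'$.
\end{itemize}
Minkowski's relation $\sum\pm\varrho_Ff_F=0$ for the polytope $C$ shows that the sum in \eqref{kirch} equals $\kappa_C\mu$, for a real constant $\kappa_C$. Since the $f_F$ span $\ft^*$, these arrows, together with $\mu$, generate $\sA$. Proposition \ref{algebra} now gives:

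\begin{proposition}\label{embed}
This representation defines closed embeddings $\sX\subset\sQ\times\cx$ and $X\subset\sB$, and $X_\reg\subset\sB^s$.\qed
\end{proposition}

Concretely, $X$ is the closure in $\sB$ of the representations on the spaces of functions on generic $W$-orbits of pairs $(y,\nu)$.

\section{Twistor lines of Coulomb branches}\label{main}

\begin{theorem}\label{one}
For every $G$, $N$ and coupling, $R_\zeta(X)=X$ for all $\zeta\in\cx$. Consequently $X$ is a closed subvariety of $\sB$ for every complex structure, and $X_\reg$ is a hyperk\"ahler submanifold of $\sB^s$. Its complex symplectic form at $\zeta=0$ is a nonzero constant multiple of that of \cite{BFN}. The induced $L^2$-metric depends only on $G$, $N$ and the coupling, and it is complete if $X$ is smooth.
\end{theorem}

\begin{theorem}\label{two}
The twistor lines of $X_\reg$ are exactly the admissible spectral data. In particular, exactly one admissible spectral datum passes through each point of $X_\reg$.
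\end{theorem}

We prove the two theorems together. Throughout the proof, $\mu(\zeta)$ denotes $\mu-\bar\mu\zeta^2$. The essential step is the following.

\begin{proposition}\label{far}
There is a nonempty open subset of $\sX^\circ$ with the following property. Each of its points is the value at $0$ of a $\tau$-invariant curve $\sigma:\cx\to\sX$ which lies over $\mu(\zeta)$ and is the image of a twistor line of $\sN$. Along this line $a=0$, the moment maps at the vertices are $\kappa_C\mu(\zeta)$, and the forms $H_C$ are positive.
\end{proposition}

\subsection{Well-separated spectral data}
We perturb twistor lines of Gibbons--Manton type \cite{GM}. Fix a generic real quadratic $x(\zeta)=x_0+x_1\zeta+x_2\zeta^2$ with values in $\ft$, and a generic $\mu_0$. For $f\in\Phi\cup\{\pm m_j\}$, let $f(x)$ be the value of $f$ at $(x(\zeta),\mu_0(\zeta))$.

Factorise $f(x)/\zeta=b_fb_f^\star$, with $b_f$ of degree one, and let $\zeta_f$ be the zero of $b_f$. The points $\zeta_f$ lie in $\cx^*$ and are distinct for distinct $f$, and $\zeta_{-f}$ is antipodal to $\zeta_f$.

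Put $l(z)=(z,x_1/2+x_2\zeta)$, so that $l(z)+l(z)^\star=(z,x)/\zeta$. If $b_\alpha=b+b'\zeta$, then the value of $l(\alpha^\vee)$ at $\zeta_\alpha$ is a positive multiple of $-(|b|^2+|b'|^2)$. We can therefore choose small disjoint discs $D_f\ni\zeta_f$, permuted by the antipodal map, such that
\begin{equation}\label{decay}\operatorname{Re}l(\alpha^\vee)\le-c<0\quad\text{on }D_\alpha.\end{equation}
Let $U\subset\oP^1$ be the complement of smaller concentric closed discs, also antipodally symmetric. For large $t$, set
$$\gamma_{c,z}=e^{-tl(z)}\prod_{\alpha\in\Phi}(\sqrt t\,b_\alpha)^{\lfloor\alpha\rfloor}\prod_j(\sqrt t\,b_{m_j})^{-n_j(c)},\qquad\gamma_c=\gamma_{c,z_c},$$
where $\lfloor\alpha\rfloor$ is evaluated on $c$. Then $\gamma_{c,z}\gamma_{c,z}^\star$ is the value of $h_{c,z}$ at $(tx,t\mu_0)$.

On $U\cap\cx$ we look for $(y,\nu,\mu)$ of the form
$$y=tx+y',\qquad\mu=t\mu_0+\mu',\qquad\nu^\lambda=\frac{\gamma_c}{\gamma_{c+\lambda}}\,e^{(\lambda,v)}\prod_j\Bigl(\frac{m_j}{t\,m_j(x)}\Bigr)^{\beta_j(\lambda)/2}.$$
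The reality conditions, including \eqref{real}, become $y'^\star=-y'/\zeta^2$ and $v+v^\star=y'/\zeta$. Thus $\psi=(y',v)$ is a real section over $U$ of the bundle with transition map $(y',v)\mapsto(y'/\zeta^2,v-y'/\zeta)$. This bundle is $\ft\otimes\sO(1)^{\oplus2}$.

On the annulus $U\cap D_\alpha$ define
$$q=\nu^{\alpha^\vee},\quad\xi=\frac{\alpha(y)}{1-q},\quad\xi'=q\xi,\quad y_\alpha=y+\xi'\alpha^\vee,\quad\nu_\alpha^\lambda=\nu^\lambda\xi^{\alpha(\lambda)}.$$
Since $\sum\beta_j(\alpha^\vee)=0$, we have $q=e^{tl(\alpha^\vee)}O(1)$ for bounded $\psi$, and this is exponentially small by \eqref{decay}. We impose two conditions:
\begin{itemize}
\item[(1)] $(y,\nu)$ extends holomorphically over each $D_{-m_j}$;
\item[(2)] $(y_\alpha,\nu_\alpha)$ extends holomorphically over $D_\alpha$, for each $\alpha>0$.
\end{itemize}
These conditions involve exactly one disc from each antipodal pair. On these discs the functions $\gamma_c/\gamma_{c+\lambda}$, respectively $(t\alpha(x))^{\alpha(\lambda)}\gamma_c/\gamma_{c+\lambda}$, are holomorphic and invertible. We divide by them, take logarithms, and subtract $tx$ from the first component. It is then enough to make the principal parts of certain expressions $\psi+\mathcal R_{f,t}(\psi,\mu')$ vanish. Here $\mathcal R_{f,t}\to0$ in $C^1$ as $t\to\infty$, uniformly on bounded sets for the supremum norm.

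Consider the linear map which sends a bounded real section $\psi$ to $\psi(0)$ and to its principal parts on these discs. It is an isomorphism, because $H^1(\sO(1))=0$ and because global real sections correspond bijectively to their values at $0$. By the implicit function theorem, for large $t$ and for all small $\psi(0)$ and $\mu'$ there is a solution of (1) and (2), with $\|\psi\|\le C|\psi(0)|+o(1)$. The values of $(y,\nu,\mu)$ at $\zeta=0$ fill an open subset of $\sX^\circ$.

Since $\xi+\xi'=\alpha(y_\alpha)$ and $\xi\xi'=\nu_\alpha^{\alpha^\vee}$, the equation
$$\xi^2-\alpha(y_\alpha)\xi+\nu_\alpha^{\alpha^\vee}=0$$
defines a double cover $\tilde D_\alpha$ of $D_\alpha$, on which $\xi$ is invertible. The pair $(y,\nu)$ extends to $\tilde D_\alpha$, and the covering involution $\xi\leftrightarrow\xi'$ acts on it by $s_\alpha$. At each point of $\tilde D_\alpha$ one of $\xi,\xi'$ is exponentially small, so one of $y,s_\alpha y$ equals $tx+O(1)$. Hence no root other than $\pm\alpha$ vanishes on $\tilde D_\alpha$.

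\subsection{The bundles}
Over $U\cap\cx$ and the discs $D_{-m_j}$, let $V_c$ be the bundle of functions $f$ on the orbit $\hat Wc$ which satisfy $f(c'+\lambda)=\nu^\lambda f(c')$. Over $U\cap\cx$ this is the pull-back of $\sV_c$: an element $\phi\in\sK$ corresponds to $f(wc)=(w\phi)(y,\nu,\mu)$.

Over $D_\alpha$, $\alpha>0$, we require that each $f(c')$ extend to a holomorphic function on $\tilde D_\alpha$ whose value on the other sheet is $f(s_\alpha c')$. The generators of $\sA$ preserve these bundles. For $\partial$, this holds because $\alpha(y)=\xi-\xi'$ divides both $1-q$ and the difference of the two values of any holomorphic function on $\tilde D_\alpha$.

Over the antipodal discs we extend $V_c$ by duality, so that $H_c$ is nondegenerate on all of $\cx^*$. The generators extend as well, because their adjoints are holomorphic. We have thus constructed a holomorphic family of representations over $\cx$ which satisfies \eqref{adj}. Its image in $\sQ\times\cx$ lies in $\sX$ over $U\cap\cx$, and hence everywhere.

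\subsection{Positivity}
Let $(c,z)$ be one of the pairs in Definition \ref{adm}. Over $U$ we use the coordinates $\gamma_{wc,wz}f(wc)$, one for each $\Lambda$-orbit in $\hat Wc$. A different choice of representatives changes them by factors close to $1$. In these coordinates $H_{c,z}$ is close to a positive constant multiple of the identity, on compact subsets of $U\cap\cx^*$. The same coordinates are valid over the discs $D_{-m_j}$.

Over $D_\alpha$ the bundle splits into blocks, indexed by the orbits of the group generated by $\Lambda$ and $s_\alpha$. There are two kinds.

If a cell $c'$ of the block lies in a wall $\alpha=n$, then $f(s_\alpha c')=q^{-n}f(c')$. The block has rank one and is generated by $\xi^{-n}$. Since $\gamma_{c'}$ has order $n$ at $\zeta_\alpha$ and $\xi/(t\alpha(x))\to1$ on the annulus, the block has a frame whose coordinate is close to $1$.

Otherwise the block contains a cell $c'$ on which $0<\alpha<1$. Let $z'$ be the corresponding image of $z$, and put $\gamma'=\gamma_{c',z'}$ and $\gamma''=\gamma_{s_\alpha c',s_\alpha z'}$. Both $\gamma'$ and $\alpha(x)\gamma''$ are holomorphic and invertible on $D_\alpha$. The functions $1$ and $\xi'$ form a basis of $\sO(\tilde D_\alpha)$ over $\sO(D_\alpha)$, so $1/\gamma'$ and $\xi'/(t\alpha(x)\gamma'')$ form a frame of the block. On the annulus their coordinates are
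$$\Bigl(1,\ \frac{\gamma''}{\gamma'}\Bigr)\qquad\text{and}\qquad\frac{\xi}{t\alpha(x)}\Bigl(q\,\frac{\gamma'}{\gamma''},\ 1\Bigr).$$
The powers of $\sqrt t$ in $\gamma'$ and $\gamma''$ are equal. By \eqref{decay}, the off-diagonal entries are therefore
\begin{equation}\label{off}O\bigl(e^{-ct\,\alpha(z')}\bigr)\qquad\text{and}\qquad O\bigl(e^{-ct(1-\alpha(z'))}\bigr).\end{equation}

By \eqref{alcove}, $\alpha(z')$ stays in a compact subset of $(0,1)$, except near the end $z_F$ of a root segment. There we write $(z-z_F,\cdot)=sf_F$, and the entries \eqref{off} are $O(e^{-c'ts})$. Choose a large constant $\Sigma$, and leave aside for the moment the range $s\le\Sigma/t$. For large $t$ and small $\psi(0)$, all the transition matrices are then close to the identity. This includes those over the antipodal discs, which are dual to the ones we have computed. Since positivity is an open condition, $H_{c,z}$ is positive.

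It remains to treat $0<s\le\Sigma/t$. We now know that $H_F$ is positive. In a suitable orthonormal frame for it, $Y/t^2$ is close to a diagonal matrix $Y_0$ with entries of the form $\alpha(x)^2$. The forms $H^s_{0,Y_0}$ are positive for all $s>0$. Indeed, after a rotation each entry of $Y_0$ is $r^2\zeta^2$, and this comes from the solution
$$A_0=\frac{r}{\sinh rs}\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad A_1=r\coth(rs)\diag(-1,1),$$
which exists on $(0,\infty)$. By \eqref{scale}, the compact family $H^1_{0,\varsigma^2Y_0}$, $0\le\varsigma\le\Sigma$, consists of positive forms. The same is then true with $Y/t^2$ in place of $Y_0$. Applying \eqref{scale} again, $H_{C,z}=H^s_{0,Y}$ is positive for $0<s\le\Sigma/t$.

Now choose orthonormal frames for the forms $H_c$. By \eqref{adj} and Lemma \ref{lines}, our family is a twistor line of $\sN$. Its moment maps were computed in \S\ref{graph}. This proves Proposition \ref{far}.\qed

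\subsection{Proof of Theorem \ref{one}}
The representation at a point $p\in\sX^s$ is simple. Its orbit therefore contains a unique $K$-orbit of zeros of the real moment map. Let $\sigma_p(\zeta)\in\sQ\times\cx$ consist of the value at $\zeta$ of the corresponding twistor line, together with $\mu(\zeta)$. The map $\sigma_p$ depends continuously on $p$. By the implicit function theorem, it depends real-analytically on $p\in\sX^\circ$.

On the open set of Proposition \ref{far}, $\sigma_p$ is the curve constructed there, since $\mu(\zeta)$ has no linear term. Hence, on this open set, $\sigma_p$ lies in $\sX$ and is $\tau$-invariant. Since $\sX^\circ$ is connected, both statements hold on all of $\sX^\circ$, and by continuity on $\sX^s$. Setting $\mu=0$ and taking closures gives $R_\zeta(X)\subset X$.

The map $R_\zeta$ is a real-analytic diffeomorphism of $\sB^s$, so $R_\zeta(X)$ contains an open subset of $X_\reg$. Analytic continuation, now applied to $R_\zeta^{-1}$, gives $R_\zeta(X)=X$. The tangent spaces of $X_\reg$ are thus invariant under every $I_\zeta$. It follows that $X_\reg$ is a hyperk\"ahler submanifold and that $R_\zeta(X_\reg)=X_\reg$. Completeness follows because $X$ is closed in $\sB$.

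We compute the symplectic form on $X\cap\sX^\circ$. Choose representatives of the chambers modulo $\Lambda$, and use the values of $f$ on them as coordinates. The chambers on the two sides of a facet $F$ are translates of representatives by some $\lambda_-$ and $\lambda_+$; put $\lambda_F=\lambda_+-\lambda_-$. The corresponding entry of $B$ is $\beta_j\nu^{-\lambda_F}$ for a matter facet, and that of $g$ is $\nu^{-\lambda_F}$ for a coupling facet. For a root facet, the corresponding block of $g$ is
$$\diag(\nu^{-\lambda_+},\nu^{-\lambda_-})\begin{pmatrix}1&\alpha\\1&-\alpha\end{pmatrix}.$$
In all three cases the facet contributes $-\varrho_F\,df_F\wedge d\log\nu^{\lambda_F}$. The divergence theorem, applied to the union of the representatives, gives
$$\sum_{F\bmod\Lambda}\varrho_F\,f_F\otimes\lambda_F=\vol(\ft_\oR/\Lambda)\cdot{\rm Id}.$$
The form is therefore $-\vol(\ft_\oR/\Lambda)\langle dy\wedge d\log\nu\rangle$.

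Finally, the solutions of (1) and (2) do not involve the shifts $\varphi$ or the decomposition \eqref{coupling}. By analytic continuation, neither do the twistor lines. The twistor lines and the symplectic form determine the metric.\qed

\subsection{Proof of Theorem \ref{two}}
Let $\sigma$ be admissible. In orthonormal frames for the forms $H_c$, the bundles $\sigma^*\sV_C$ give a twistor line of $\sN$, by \eqref{adj} and Lemma \ref{lines}. This line satisfies \eqref{kirch}, so $\sigma(\zeta)=R_\zeta(\sigma(0))$.

Conversely, let $p\in\sX^s$. The representations along its twistor line have scalar stabilisers, so they are simple and $\sigma_p$ lies in $\sX^s$. They have the same traces as $\sigma_p^*\bigoplus\sV_C$, so the two families are isomorphic over $\cx$.

By Lemma \ref{lines} and \eqref{adj}, every arrow has the same adjoint with respect to the standard forms $f'^\star f$ as with respect to the forms $H_C$. By Schur's lemma, the two systems of forms differ by a scalar function $\phi=\phi^\star$ without zeros on $\cx^*$. Such a function has winding number zero, and splitting the Laurent series of $\log\phi$ gives $\phi=\pm g^\star g$.

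The sign depends continuously on $p$, the set $\sX^s$ is connected, and the sign is $+$ on the open set of Proposition \ref{far}. Hence the forms $H_C$ are positive for every $p$. The remaining conditions of Definition \ref{adm} follow from \eqref{adj} and Lemma \ref{lines}.\qed

\section{Examples}

\subsection{The Atiyah--Hitchin manifold}
For $G=SL_2$ and $N=0$, the graph has one vertex and two root edges. Equations \eqref{kirch} join them into a traceless solution of rank two on an interval, with a pole at each end. We recover the centred monopoles of charge two, and Definition \ref{adm}(b) becomes Hitchin's condition $H^0(S,L^s)=0$.

\subsection{Quivers}
Let $G=\prod GL_{k_i}$ and let $N$ be the space of representations of a quiver. The cameral curve is then the curve of orderings of the fibres of spectral curves $S_i\subset T\oP^1$ of degrees $k_i$. Generically, $\nu$ amounts to meromorphic sections of powers of $L$ on the $S_i$, with divisors supported on their intersections. These are spectral data of the kind used in \cite{Bie}, and Theorem \ref{two} determines which of them are twistor lines.

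For a Dynkin quiver, $X$ is the smooth variety of based rational maps of degree $(k_i)$ into the corresponding flag manifold \cite{BFN2}. This variety parametrises framed monopoles \cite{Jar}. We obtain descriptions of it by Nahm's equations and by spectral curves in all simply-laced types, including $E_6$, $E_7$ and $E_8$. We have not compared the resulting complete metric with the $L^2$-metric defined by the Bogomolny equations.

Star-shaped quivers, with the diagonal $\cx^*$ divided out as in \S\ref{other}, give the Moore--Tachikawa varieties of type $A$ \cite{BFN3}.

\subsection{Other groups, and masses}\label{other}
An arbitrary $G$ is a quotient $\tilde G/T'$, where $T'$ is a central torus and $\tilde G$ has simply connected derived group. Extend the coupling to $\tilde G$ as an orthogonal sum. Then $X(G,N)\subset X(\tilde G,N)$ is defined by the equations $(\lambda,y)=0$ and $\nu^\lambda=1$, where $\lambda$ runs over the cocharacters of $T'$. Locally, $X(\tilde G,N)$ is the product of this subvariety with a smooth factor.

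Along a twistor line, $(\lambda,y)$ is a real quadratic $c_0+c_1\zeta+c_2\zeta^2$, and \eqref{real} gives $\nu^\lambda=\exp(i\vartheta+c_1/2+c_2\zeta)$ with $\vartheta\in\oR$. So if the defining equations hold at $\zeta=0$, they hold for all $\zeta$. Theorems \ref{one} and \ref{two} are therefore valid for $G$, with the graph and the bundles of $\tilde G$.

Finally, suppose that a torus $T''$ acts on $N$ and commutes with $G$. The compact dual torus acts on $X(G\times T'',N)$ by multiplying the $\nu^\lambda$ by phases. This action preserves admissibility, so it is triholomorphic by Theorem \ref{two}. Its moment map is the $T''$-component of $y$. The mass deformations of $X(G,N)$ are the corresponding reductions \cite{BFN}.

\end{document}
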